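# Focusing, collisions and singular times for the porous medium equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the singularities of the moving free boundary of the porous medium equation, for every $m>1$, every dimension $n\ge2$ and arbitrary bounded initial data. The focusing points, where the pressure fails to grow at most linearly, form a set of Hausdorff dimension at most $n-2$, and this bound is attained. Outside a set of dimension at most $n-2$, the singular points are head-on collisions of two fronts with $C^\infty$ expansions, and they lie on countably many $C^\infty$ hypersurfaces. Consequently, the singular times have dimension zero in the plane and dimension at most $1/2$ in $\mathbb R^3$. The proof starts from an estimate of Aronson–Bénilan type for the full space-time Hessian of a potential of the density. It uses no monotonicity formula.

**2020 MSC.** 35K65; 35R35; 35B44; 35B65; 76S05.

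## 1 Introduction

The porous medium equation (PME) models the filtration of a gas and the spreading of crowded cell populations. It reads
$$\partial_t\rho=\Delta\rho^m\quad\text{in }\mathbb R^n\times(0,\infty),\qquad \rho(\cdot,0)=\rho_0\ge0,\qquad m>1,\quad n\ge2. \tag{1.1}$$
The density moves with velocity $-\nabla P$, where the pressure satisfies
$$P:=\frac m{m-1}\rho^{m-1},\qquad \partial_tP=(m-1)P\Delta P+|\nabla P|^2. \tag{1.2}$$
The gas invades the initially empty region $\Omega:=\mathbb R^n\setminus\operatorname{supp}\rho_0$ and never retreats. The moving free boundary is therefore the graph of the arrival time,
$$T(x):=\inf\{t>0:\rho(x,t)>0\},\qquad \Gamma:=\{(x,T(x)):x\in\Omega\}.$$
The model solutions are the planar fronts with speed $1/|p|$,
$$\Pi_p(x,t):=|p|^{-2}(t-p\cdot x)_+,\qquad p\in\mathbb R^n\setminus\{0\}.$$

**Singularities of the free boundary.** Two mechanisms destroy the smoothness of $\Gamma$. Two fronts may *collide*, as already happens on the line. A hole may also *focus*, that is, close with unbounded speed, and the pressure is then not Lipschitz [4, 1]. Focusing is impossible for $n=1$ by Aronson's theorem [2] and occurs at a point for $n=2$. This suggests that it is always confined to codimension two.

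We prove that this is so. We also determine the structure of the collisions and bound the set of times at which singularities occur.

**Review of literature.** Caffarelli and Friedman [9] proved the Hölder continuity of $\rho$ and $T$. For compactly supported non-degenerate data and large times, the free boundary is Lipschitz [10], $C^{1,\alpha}$ [11] and smooth [21]. Short-time smoothness is proved in [13]. Kienzler, Koch and Vázquez [20] showed that a solution close to a planar front is smooth, and they removed the non-degeneracy assumption for large times.

Singularities appear at intermediate times. There, one has the bound $\nabla P\in L^4$ of [14] and bounds on the dimension of the whole free boundary [23]. Liu, Wang and Zhou [22] recently constructed a solution with infinitely many singular times. We know of no earlier estimate of the focusing set, and of no expansion to all orders at collisions for $n\geq2$.

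More is known for problems of obstacle type. For the Stefan problem, Figalli, Ros-Oton and Serra [18] proved that the singular set is covered by $C^\infty$ manifolds up to a set of dimension $n-2$, and that the singular times in $\mathbb R^3$ have dimension at most $1/2$. Theorems 2.2 and 2.3 below are the PME counterparts of these results. The passage from the singular set to its time slices follows their scheme. For Hele-Shaw flow, the formal limit $m=\infty$, collisions and hole closings are distinguished in [12].

Related devices appear in the work of He, Li and Perthame [19] on the incompressible limit of the Patlak–Keller–Segel model. They gain regularity by applying $\Delta^{-1}$ to the equation. They also prove estimates of Aronson–Bénilan (AB) type [3] by differentiating twice, discarding a square and controlling only a negative part. Our estimate in Section 3 resembles a combination of the two.

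**Difficulties and novelties.** The analysis in [18] rests on quadratic blow-ups and frequency formulas, which are not available for (1.1). Focusing has anomalous exponents and non-radial profiles, which have not been classified. Moreover, a fast wave can travel over a slow precursor, so the shape of $\Gamma$ does not control the size of $P$. We proceed as follows.

- The potential $w=\int_0^t\rho^m\,ds$ solves the convex equation $\partial_tw=(\Delta w)^m$ in $\Omega$. We prove $D^2_{x,t}w\ge-C\partial_tw$ and identify the singular points with the critical points of $T$. These preparatory steps (Sections 3 and 4) are in the spirit of Caffarelli's work on the Stefan problem [6, 7]. A one-sided second derivative bound for the interface on the line is in [8].
- Outside a set of dimension $n-2$, a singular point is surrounded by other singular points at a sufficiently rich sequence of scales. At those scales $\nabla w$ is almost parallel to a fixed line.
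- This alignment gives a minimum principle for the inverse speed $|\nabla w|/\partial_tw$, with losses that are summable over all scales. Focusing is thus excluded without classifying its profiles.
- The alignment also splits the solution into two flat solutions, on regions much wider than the time left before the collision. This turns the scale-invariant estimates of [20] into expansions to all orders.

**Notations.** A point $(x,t)$ is *wet* if $\rho(x,t)>0$ and *dry* otherwise. We write $\dim$ for Hausdorff dimension and set
$$k:=\frac{2m}{m-1},\qquad \mathcal L:=\partial_t-m\rho^{m-1}\Delta .$$
Thus $\rho^m$ is a constant multiple of $P^{k/2}$. To *centre at* $x_0\in\Omega$ means to translate $(x_0,T(x_0))$ to the origin. In centred coordinates,
$$P_r(x,t):=r^{-1}P(rx,rt),\qquad T_r(x):=r^{-1}T(rx).$$

**Definition 1.1.** Let $x_0\in\Omega$ and centre at $x_0$.

- The point is *regular* if $T$ is $C^\infty$ near $0$, $\nabla T(0)\neq0$, and $P$ is $C^\infty$ up to $\Gamma$ near the origin. The other points form the *singular set* $\Sigma$, which is closed in $\Omega$.
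- It is a *collision point* if $P_r\to\Pi_{p_+}+\Pi_{p_-}$ locally uniformly in $\{t\le0\}$ as $r\to0$, where $p_\pm=\mp|p_\pm|\nu\ne0$ for some unit vector $\nu$.
- It is a *focusing point* if $\limsup_{x\to0}P(x,0)/|x|=\infty$. These points form the set $\mathcal F$.

## 2 Main results

Our only assumption is
$$0\le\rho_0\in L^\infty(\mathbb R^n),\qquad \rho_0\not\equiv0, \tag{2.1}$$
and $\rho$ is the bounded weak solution of (1.1).

**Theorem 2.1 (Focusing has codimension two).** *Assume (2.1). Every singular point is a collision point or a focusing point, and*
$$\dim\mathcal F\le n-2 .$$
*For every $m>1$ and $n\ge2$ there are data for which equality holds.*

Most of the remaining singularities have a smooth structure.

**Theorem 2.2 (Smooth structure of collisions).** *Assume (2.1). There is a set $E$ with $\mathcal F\subset E\subset\Sigma$ and $\dim E\le n-2$, such that $\Sigma\setminus E$ is a countable union of sets $S$ with the following properties.*

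1. *There are $T^\pm\in C^\infty(\mathbb R^n)$ such that each $x_0\in S$ is a collision point with $p_\pm=\nabla T^\pm(x_0)$. For every $N$,*
$$T(x)=T^\pm(x)+O(|x-x_0|^N)\quad\text{as }x\to x_0,\quad \pm\nu\cdot(x-x_0)>\tfrac12|x-x_0| .$$
2. *The set $S$ lies in a $C^\infty$ hypersurface of $\mathbb R^n$, and $\dim T(S)=0$.*

We call $T(\Sigma)$ the set of *singular times*. At any other time $t$, the free boundary $\Omega\cap\partial\{\rho(\cdot,t)>0\}$ is a $C^\infty$ hypersurface, and the pressure is $C^\infty$ up to it.

**Theorem 2.3 (Singular times).** *Assume (2.1). Then*
$$\dim T(\Sigma)=0\quad\text{if }n=2,\qquad\qquad \dim T(\Sigma)\le\tfrac12\quad\text{if }n=3 .$$
*If $n\ge4$, then $\dim(\Sigma\cap\{T=t\})\le n-4$ for almost every $t>0$.*

**Remark 2.1.** The restriction to $\Omega$ is necessary. During a waiting time the free boundary stays on $\partial\operatorname{supp}\rho_0$, which can be arbitrarily rough. Once $\rho>0$ on $\operatorname{supp}\rho_0$, the theorems describe the entire free boundary.

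The known results that we use are stated in the Appendix.

## 3 Aronson–Bénilan estimate for the potential

We begin with some classical consequences of Theorem A.1. The AB inequality and (1.2) give
$$\partial_tP\ge|\nabla P|^2-P/t\quad\text{in the wet set.} \tag{3.1}$$
Hence $tP$ is nondecreasing in time, the wet set is $\{t>T(x)\}$, and $T$ is upper semicontinuous. Along a segment with velocity $v$, the derivative of $tP$ is at least $-t|v|^2/4$ as long as $P>0$. Integrating up to the first zero of $P$, we find
$$P(x,t)\le\frac st\,\frac{|x-y|^2}{4(s-t)}\qquad\text{if }0<t<s\text{ and }P(y,s)=0. \tag{3.2}$$

For $a,b>0$ and $C=4n(m-1)+8$, the function $e^{Cb(t-s)}(a+b|x|^2)$ is a supersolution of (1.2) while the exponential is at most $2$. So there is $c_1=c_1(n,m)>0$ such that, on any cylinder $\bar B_R\times[s,s+\tau]$ with $b\tau\le c_1$,
$$P\le a+b|x|^2\ \text{ on the parabolic boundary}\quad\Longrightarrow\quad P\le2(a+b|x|^2). \tag{3.3}$$

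Now let $w(x,t):=\int_0^t\rho^m(x,s)\,ds$ be the Baiocchi variable, so that $\Delta w=\rho-\rho_0$. Over $\Omega$ we have
$$\Delta w=\rho,\qquad \partial_tw=\rho^m=(\Delta w)^m. \tag{3.4}$$
Since $\rho$ is locally Hölder continuous, Schauder estimates show that $\nabla w$ and $\nabla^2w$ are continuous in $(x,t)$. At a dry point, $w$ attains its minimum $0$ and $\Delta w=0$. Therefore
$$w,\ \partial_tw,\ \nabla w,\ \nabla^2w\quad\text{vanish on the dry set.} \tag{3.5}$$
In the wet set, $w$ is smooth by (3.4). For $\xi\in\mathbb R^{n+1}$, differentiation gives
$$\mathcal L\,\partial_\xi w=0,\qquad \mathcal L\,\partial_{\xi\xi}w=m(m-1)\rho^{m-2}(\partial_\xi\rho)^2\ge0. \tag{3.6}$$

The next lemma localizes one-sided bounds for $\mathcal L$. It applies to any continuous nonnegative local solution of the PME.

**Lemma 3.1 (Comparison with $\rho^m$).** *Let $Z=\bar B_R(y)\times[s-\tau,s]$. Let $g$ be smooth in the wet part of $Z$, with $\mathcal Lg\le0$. Assume that $g_+$, extended by zero, is continuous on $Z$, vanishes at $t=s-\tau$, and is at most $G$. Then*
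$$g_+(y,t)\le C_0\,G\,(\tau/R^2)^{k/2}\rho^m(y,t)\qquad\text{for }s-\tau\le t\le s,$$
*where $C_0=C_0(n,m)$. In particular, if the bottom of $Z$ is dry and $(y,s)$ is wet, then*
$$\max_ZP\ge c_0R^2/\tau,\qquad c_0=c_0(n,m)>0. \tag{3.7}$$

*Proof.* Take $y=0$ and $s=\tau$. Young's inequality with exponents $m=k/(k-2)$ and $k/2$ gives
$$-\tau\mathcal L|x|^k=mk(k+n-2)\,\tau\rho^{m-1}|x|^{k-2}\le|x|^k+C\tau^{k/2}\rho^m .$$
Since $\mathcal L\rho^m=0$, the function $\Psi=e^{t/\tau}(|x|^k+C\tau^{k/2}\rho^m)$ satisfies $\mathcal L\Psi\ge0$ in the wet set.

A positive maximum of $g_+-GR^{-k}\Psi-\varepsilon t$ would be attained at a wet point where $g>0$, off the parabolic boundary. This is impossible, because $\mathcal L$ of this function is at most $-\varepsilon$ there. So $g_+\le GR^{-k}\Psi$, and we evaluate at $x=0$. The choice $g=\rho^m$ gives (3.7). ∎

**Proposition 3.2 (AB estimate for $w$).** *For each compact subset of $\Omega\times[0,\infty)$ there is $C$ such that, at its wet points,*
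$$|\nabla w|\le C\partial_tw,\qquad \partial_{\xi\xi}w\ge-C|\xi|^2\partial_tw\quad\text{for all }\xi\in\mathbb R^{n+1}.$$

*Proof.* We apply Lemma 3.1 on cylinders over $\Omega$ of a fixed radius, whose bottoms lie at a positive time so small that they are dry. The choice $g=\partial_ew$, with $e\in\mathbb R^n$ a unit vector, gives the first bound.

For a unit vector $\xi=(e,\sigma)$, inequality (3.1) yields
$$\partial_{\xi\xi}w=\partial_{ee}w+2\sigma\rho\,\partial_eP+\sigma^2\rho\,\partial_tP\ \ge\ -|\nabla^2w|-\rho-\rho P/t .$$
By (3.5), the negative part of $\partial_{\xi\xi}w$ extends continuously by zero to the dry set. It is locally bounded, uniformly in $\xi$. By (3.6), the lemma applies to $g=-\partial_{\xi\xi}w$. ∎

On the wet set we introduce the vector field
$$q:=-\nabla w/\partial_tw .$$
Its length is the inverse speed of the level sets of $w$.

**Proposition 3.3 (Semiconcavity of the arrival time).** *Let $B\subset\Omega$ be a closed ball. There are $\Lambda,w_0>0$ such that $T$ is $\Lambda$-Lipschitz and $T-\Lambda|x|^2$ is concave on $B$. At every wet point $(x,t)$ with $x\in B$ and $w(x,t)<w_0$,*
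$$|q(x,t)|\le\Lambda,\qquad T(z)\le t+q(x,t)\cdot(z-x)+\Lambda|z-x|^2\quad\text{for all }z\in B. \tag{3.8}$$

*Proof.* Fix $t_*>\sup_BT$ and let $w_0=\min_Bw(\cdot,t_*)>0$. For $0<\varepsilon<w_0$, the equation $w(x,\theta_\varepsilon(x))=\varepsilon$ defines a smooth function with $T<\theta_\varepsilon<t_*$ on $B$. It satisfies
$$\nabla\theta_\varepsilon=q,\qquad \partial_{ee}\theta_\varepsilon=-\partial_{\xi\xi}w/\partial_tw\quad\text{with }\xi=(e,q\cdot e).$$
Proposition 3.2 gives $|\nabla\theta_\varepsilon|\le\Lambda$ and $\nabla^2\theta_\varepsilon\le2\Lambda I$, with $\Lambda$ independent of $\varepsilon$. Taking $\varepsilon=w(x,t)$ gives (3.8). Letting $\varepsilon\to0$ gives the statements on $T$. ∎

In centred coordinates, (3.8) holds at all wet points with $|x|$ and $t_+$ small. We only use it there.

## 4 Blow-up limits and regular points

Centre at $x_0\in\Omega$. By Proposition 3.3, $T_r$ converges locally uniformly to a concave, $\Lambda$-Lipschitz, positively $1$-homogeneous function $H$, and
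$$T(z)\le H(z)+\Lambda|z|^2\quad\text{for }z\in B. \tag{4.1}$$

**Proposition 4.1 (Points of linear growth).** *If $x_0\notin\mathcal F$, one of the following holds.*

1. *$H(x)=p\cdot x$ with $p\ne0$, and $P_r\to\Pi_p$ locally uniformly in $\mathbb R^{n+1}$.*
2. *$x_0$ is a collision point and $H(x)=\min(p_+\cdot x,\,p_-\cdot x)$.*

*Proof. Step 1: compactness.* Since $P$ is bounded, there is $A$ with $P(x,0)\le A|x|\le Ar+A|x|^2/r$ for all $x$ and all $r>0$. We apply (3.3) on large balls and choose $r=|x|+At/c_1$. This gives $P\le C(|x|+|t|)$ for $t\ge0$. The same bound holds for small negative times by (3.1).

Let $\rho_r$ be the density associated with $P_r$, and let $w_r(x,t)=r^{-2-1/(m-1)}w(rx,rt)$. Then $w_r$ is the time integral of $\rho_r^m$, and (3.4) holds for this pair. By Theorem A.1 and interior gradient estimates, along a subsequence
$$(\rho_r,w_r,\nabla w_r)\to(\bar\rho,\bar w,\nabla\bar w)\quad\text{locally uniformly.}$$
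The limit satisfies (3.4) and $|\nabla\bar w|\le\Lambda\partial_t\bar w$. The density $\bar\rho$ is nondecreasing in time and vanishes on $\{t\le H(x)\}$.

Apply (3.7) to $P_r$ on $\bar B_R(y)\times[T_r(y)-\Lambda R,T_r(y)+R]$, for arbitrary $R>0$. It shows that $(y,H(y))$ is a limit of points where $\bar\rho>0$, and hence $\bar w>0$. The bound on $\nabla\bar w$ then gives $\bar w(y,t)>0$ for $t>H(y)$. By monotonicity, the wet set of $\bar\rho$ is exactly $\{t>H(x)\}$.

*Step 2: zeros of directional derivatives.* Let $\bar q=-\nabla\bar w/\partial_t\bar w$. In the limit, (3.8) becomes $H(z)\le t+\bar q(x,t)\cdot(z-x)$ for all $z$. By homogeneity, $H(y)\le\bar q\cdot y$ for all $y$. Thus
$$g_y:=-y\cdot\nabla\bar w-H(y)\,\partial_t\bar w\ge0 .$$
This function solves the linearized equation in the wet set.

We claim that $g_y$ vanishes at wet points arbitrarily close to $(y,H(y))$. The argument is of boundary Harnack type, compare [15]. If the claim fails, then for some $R>0$ we have $g_y>0$ on the wet part of
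$$Z=\bar B_{2R}(y)\times[H(y)-2\Lambda R,\,H(y)+R].$$
The bottom of $Z$ is dry. Given $\delta>0$, compactness of $Z\cap\{\bar\rho^m\ge\delta\}$ gives $M>0$ with $\bar\rho^m-Mg_y\le\delta$ on $Z$. For $\delta$ small, Lemma 3.1 improves this to
$$\bar\rho^m-Mg_y\le\tfrac12\bar\rho^m\quad\text{near }(y,H(y)).$$
So $\bar w$ is nonincreasing there in the direction $(y,H(y)+\frac1{2M})$. But this direction leads from the dry point $(y,H(y))$ into the wet set, a contradiction.

Since $g_{sy}=sg_y$, the function $g_y$ has wet zeros arbitrarily close to $(sy,sH(y))$ for every $s>0$.

*Step 3: $H$ is positive somewhere.* If $H(y)>0$, then $g_y$ has wet zeros at arbitrarily large times. The slices $\{H<t\}$ with $t>0$ are star-shaped, so the strong maximum principle gives $g_y\equiv0$. Hence $\bar q\cdot y=H(y)$ for an open set of vectors $y$, and $\bar q$ is a constant $p\ne0$.

Then $\bar w$ is a function of $t-p\cdot x$. It follows that $H(x)=p\cdot x$, and (3.4) gives $\bar P=\Pi_p$.

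*Step 4: $H\le0$.* Let $U$ be a component of the open cone $\{H<0\}$. For $t<0$ the set $U\cap\{H<t\}$ is connected, since any path in $U$ can be dilated into it. For $y\in U$, we use Step 2 with $s\to0$ and the strong maximum principle. They give $g_y=0$ on $\{x\in U,\ H(x)<t<0\}$.

Hence $\bar q$ is a constant $p$ on this set, and $H(y)=p\cdot y$ on $U$. As $H=0$ on $\partial U$, the set $U$ is the half-space $\{p\cdot y<0\}$. As in Step 3, $\bar P=\Pi_p$ on $U\times(-\infty,0]$.

The function $H$ cannot vanish on a ball $\bar B_R(y)$. Otherwise (3.7) on $\bar B_R(y)\times[0,\tau]$, with $\tau\to0$, would contradict the local boundedness of $\bar P$. So $\{H<0\}$ consists of two opposite half-spaces, which is case 2.

In both cases $H$ determines the limit on the stated region, so the whole family converges there. ∎

**Proposition 4.2 (Singular points are critical points).** *A point is singular if and only if $H\le0$. Every singular point is a collision point or a focusing point. Moreover,*
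$$|T(x)-T(z)|\le\Lambda|x-z|^2\qquad\text{for }x,z\in\Sigma\text{ in the interior of }B. \tag{4.2}$$

*Proof.* Suppose $H(e)=2c>0$ for a unit vector $e$. Then $P(re,cr)=0$ for small $r$, and (3.2) gives $P(x,0)\le Cr$ for $|x|=r$. So case 1 of Proposition 4.1 holds.

For small $r$, Theorem A.2 applies to $P_r$ on the cylinder with top centre $(p/(4|p|),|p|/4)$. Its conclusion covers a neighbourhood of the origin, so the point is regular. Conversely, at a regular point $H$ is linear and nonzero.

The second statement now follows from Proposition 4.1. Finally, (4.2) follows from (4.1) at $x$ and at $z$. ∎

## 5 Exceptional set and linear growth of the pressure

Let $\beta$ be the Hölder exponent of Theorem A.1, and set
$$\eta:=\beta/12,\qquad r_j:=2^{-(1+\eta)^j},\qquad\text{so that }r_{j+1}=r_j^{1+\eta}.$$

**Definition 5.1.** A point $x\in\Sigma$ is *surrounded at scale $r$* if there is a unit vector $\nu$ with the following property. For every unit vector $e\perp\nu$, some $z\in\Sigma$ satisfies
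$$|z-x|\le2r,\qquad e\cdot(z-x)\ge r^{1+\eta},\qquad|\nu\cdot(z-x)|\le r^{1+3\eta}.$$
Let $E_{j,L}$ be the set of points of $\Sigma$ that are surrounded at none of the scales $r_j,\dots,r_{j+L-1}$. The *exceptional set* is
$$E:=\bigcap_{L\ge1}\ \limsup_{j\to\infty}E_{j,L}.$$

**Lemma 5.2 (Size of the exceptional set).** *We have $\dim E\le n-2$.*

*Proof.* We work in a compact subset of the interior of a ball $B\subset\Omega$, with $r$ small. Let $x_0\in\Sigma$ and $t_0=T(x_0)$, and let $D$ be the convex hull of $\Sigma\cap\bar B_r(x_0)$.

*Step 1: $D$ is thin.* By (4.1), (4.2) and the concavity of $T-\Lambda|x-x_0|^2$,
$$t_0-2\Lambda r^2\le T\le t_0+\Lambda r^2\quad\text{on }D.$$
Suppose $\bar B_R(y)\subset D$. Apply (3.7) on $\bar B_R(y)\times[t_0-2\Lambda r^2,T(y)+\varepsilon]$ and let $\varepsilon\to0$. The axis of the limiting cylinder is dry, so $P\le CR^\beta$ on that cylinder. We obtain $R^{2-\beta}\le Cr^2$, and hence $R\le Cr^{1+6\eta}$.

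The width of a convex set is at most a dimensional constant times its inradius. So $D$ lies in a slab of width $r^{1+3\eta}$. Let $\nu$ be its normal and let $\pi$ be the projection onto $\nu^\perp$.

*Step 2: one scale.* Let $x\in\Sigma\cap\bar B_r(x_0)$, and suppose that $\pi x$ is at distance at least $r^{1+\eta}$ from the boundary of $\pi D$ in $\nu^\perp$. Then $x$ is surrounded at scale $r$, because a linear function attains its maximum over $D$ on $\Sigma\cap\bar B_r(x_0)$.

The boundary of $\pi D$ is the image of an $(n-2)$-sphere of radius $2r$ under the nearest point projection, which is $1$-Lipschitz. Therefore the points of $\Sigma\cap\bar B_r(x_0)$ that are not surrounded at scale $r$ are covered by $Cr^{-\eta(n-2)}$ sets of diameter at most $r^{1+\eta}$.

*Step 3: iteration.* Start from $Cr_j^{-n}$ sets of diameter at most $r_j$ and apply Step 2 $L$ times. This covers $E_{j,L}$ by
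$$C^{L+1}r_j^{-n}\,(r_j/r_{j+L})^{n-2}=C^{L+1}r_{j+L}^{-d_L},\qquad d_L:=n-2+2(1+\eta)^{-L},$$
sets of diameter at most $r_{j+L}$. Since $\sum_jr_j^\varepsilon<\infty$ for every $\varepsilon>0$, we get $\dim\limsup_jE_{j,L}\le d_L$. We let $L\to\infty$. ∎

From now on we centre at a singular point. At a wet point near the origin with $t\le0$ we have $x\ne0$, and (3.8) with $z=0$ gives
$$q\cdot x\le t+\Lambda|x|^2,\qquad |q|\ge\frac{|t|}{|x|}-\Lambda|x|. \tag{5.1}$$

**Lemma 5.3 (Alignment).** *Suppose that $0$ is surrounded at a sufficiently small scale $r$, with vector $\nu$. At every wet point with $|x|\le r^{1+3\eta}$ and $t\le-r^{1-3\eta}|x|$,*
$$|q\cdot\nu|\ge(1-r^\eta)|q|>0 .$$

*Proof.* By (5.1), $|q|\ge\frac12r^{1-3\eta}$. Let $q_\perp=q-(q\cdot\nu)\nu$, which we may assume nonzero. Take the point $z$ of Definition 5.1 for $e=-q_\perp/|q_\perp|$. By (4.2) and (3.8),
$$-4\Lambda r^2\le T(z)\le q\cdot(z-x)+9\Lambda r^2\le-|q_\perp|r^{1+\eta}+2|q|r^{1+3\eta}+9\Lambda r^2 .$$
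Hence
$$|q_\perp|\le13\Lambda r^{1-\eta}+2r^{2\eta}|q|\le(26\Lambda+2)r^{2\eta}|q|\le r^\eta|q|.\qquad∎$$

Suppose now that $0\in\Sigma\setminus E$. There is $L$ such that, for all large $j$, the origin is surrounded at one of the scales $r_{j+1},\dots,r_{j+L}$. For small $R$, let $r(R)$ be the smallest $r_j$ at which $0$ is surrounded and for which $r_j^{1+3\eta}\ge R$. By minimality,
$$r(R)^{(1+3\eta)(1+\eta)^L}<R .$$
Set $\lambda(R):=r(R)^{1-3\eta}$ and $\gamma:=\eta(1+3\eta)^{-1}(1+\eta)^{-L}$. Then $\lambda$ is nondecreasing and $\lambda(R)\le R^\gamma$. Lemma 5.3 provides unit vectors $\nu_R$ with
$$|q\cdot\nu_R|\ge(1-R^\gamma)|q|>0\quad\text{at wet points with }|x|\le R,\ t\le-\lambda(R)R. \tag{5.2}$$
Taking $R=r_j^{1+3\eta}$, where $0$ is surrounded at scale $r_j$, we also find
$$\lambda(R)\le R^{1-\beta/2}\quad\text{along a sequence }R\to0. \tag{5.3}$$

The next proof is the core of the paper. Property (5.3) starts an iteration from the Hölder estimate, and (5.2) keeps it going at every smaller scale.

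**Theorem 5.4 (Linear growth).** *No point of $\Sigma\setminus E$ is a focusing point.*

*Proof.* Let $M=M(n,m)\ge1$ be the constant fixed in Step 3. Let $R_0$ be a small radius satisfying (5.3), and put
$$R_i=16^{-i}R_0,\qquad \mu_0=R_0^{1-3\beta/4},\qquad A=M/\mu_0,$$
$$s_{-1}=2\mu_0R_0,\qquad s_i=\lambda(R_i)R_i\quad(i\ge0).$$
The sequence $(s_i)_{i\ge-1}$ is decreasing. Since $P(0,t)=0$ for $t\le0$, we have $P\le C_1R_0^\beta$ on $\bar B_{R_0}\times[-s_{-1},0]$, with $C_1$ independent of $R_0$. Define
$$\delta_0=2C_1R_0^{\beta/4},\qquad\delta_i=16A\lambda(R_{i-1})\quad(i\ge1),$$
$$\mu_{i+1}=(1-R_i^\gamma-C_*\delta_i)\,\mu_i ,$$
where $C_*=C_*(n,m)$ is the constant of Step 2. As $\lambda(R_i)\le\min(R_0^{1-\beta/2},R_i^\gamma)$,
$$\sum_{i\ge0}(R_i^\gamma+\delta_i)\le CR_0^\gamma+CMR_0^{\beta/4}|\log R_0| .$$
We choose $R_0$ so small that $\delta_i\le\min(1,c_1)$ and $\mu_i\ge\mu_0/2$ for all $i$. We shall prove by induction that

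- $(a_i)$: $\ P\le AR_i$ on $\bar B_{R_i}\times[-s_{i-1},0]$;
- $(b_i)$: $\ |q|\ge\mu_i$ at the wet points of $\bar B_{R_i}\times\{-s_{i-1}\}$.

*Step 1: the first scale.* For small $R_0$ we have $C_1R_0^\beta\le MR_0^{3\beta/4}=AR_0$, which gives $(a_0)$. At time $-s_{-1}$, (5.1) gives $|q|\ge2\mu_0-\Lambda R_0\ge\mu_0$, which is $(b_0)$.

*Step 2: the speed.* Assume $(a_i)$ and $(b_i)$, and let $Z=\bar B_{R_i}\times[-s_{i-1},-s_i]$. Then
$$s_{i-1}R_i^{-2}\max_ZP\le\delta_i .$$
This follows from the Hölder bound if $i=0$, and from $(a_i)$ if $i\ge1$. Consider
$$g=(1-R_i^\gamma)\,\mu_i\,\partial_tw-|\nu_{R_i}\cdot\nabla w| .$$
By (5.2), $\nu_{R_i}\cdot\nabla w$ has no zero in the wet part of $Z$. So $g$ is smooth there and $\mathcal Lg=0$. The function $g$ is continuous on $Z$ and vanishes on the dry set. It is nonpositive on the bottom, by $(b_i)$ and (5.2). Finally, $g\le\mu_i\max_Z\rho^m$.

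We apply Lemma 3.1 on cylinders of radius $R_i/2$. For $|x|\le R_i/2$ it gives
$$g\le C_*\mu_i\,\delta_i^{k/2}\rho^m\le C_*\mu_i\,\delta_i\,\partial_tw .$$
Hence
$$|q|\ge\mu_{i+1}\quad\text{at the wet points of }\bar B_{R_i/2}\times\{-s_i\}. \tag{5.4}$$
This contains $(b_{i+1})$.

*Step 3: the pressure.* At time $-s_i$ we have $w\ge0$, $w(0,-s_i)=0$, and $0\le\Delta w\le(AR_i)^{1/(m-1)}$ in $B_{R_i}$. The Harnack inequality and the gradient estimate for Poisson's equation give
$$|\nabla w|\le C_nR_i(AR_i)^{1/(m-1)}\quad\text{in }\bar B_{R_i/2}.$$
With (5.4), we obtain
$$\rho^m\le\frac2{\mu_0}|\nabla w|\le\frac{2C_n}M(AR_i)^{m/(m-1)}\quad\text{on }\bar B_{R_i/2}\times\{-s_i\}.$$
We fix $M$ so large that this implies $P\le AR_i/64$ there. Together with $(a_i)$, this gives
$$P\le\frac{AR_i}{64}+\frac{4A}{R_i}|x|^2$$
on the parabolic boundary of $\bar B_{R_i/2}\times[-s_i,0]$. Since $4As_i/R_i=\delta_{i+1}/4\le c_1$, estimate (3.3) applies. For $|x|\le R_i/16$ it yields $P\le AR_i/16$, which is $(a_{i+1})$.

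We conclude that $P(x,0)\le16A|x|$ for $|x|\le R_0$. ∎

*Proof of Theorem 2.1.* The alternative is in Proposition 4.2. Focusing points are singular, so Theorem 5.4 gives $\mathcal F\subset E$, and Lemma 5.2 gives the bound.

For equality, let $\rho_0$ be the indicator function of $\{1\le x_1^2+x_2^2\le4\}$. By uniqueness, $T$ depends only on $x_1^2+x_2^2$. At each point of $\{x_1=x_2=0\}$, the function $H$ is therefore a multiple of $(x_1^2+x_2^2)^{1/2}$. Neither case of Proposition 4.1 allows this, so all these points are focusing points. ∎

## 6 Smooth structure of collisions and singular times

Every point of $\Sigma\setminus E$ is now known to be a collision point. We show that both fronts stay smooth up to the instant at which they meet.

**Lemma 6.1 (Regularity up to the collision).** *Let $x_0\in\Sigma\setminus E$, centre at $x_0$, and let $\nu$ be as in Definition 1.1. There is an integer $\ell\ge2$ such that $T$ is smooth in the two cones*
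$$\mathcal C^\pm=\{|x|<1/\ell,\ \pm\nu\cdot x>|x|/2\},$$
*and $|D^jT|\le C(n,m,j,\ell)$ there for every $j\ge1$.*

*Proof. Step 1: splitting.* For small $R$, let $G=\{x\in B_R:T(x)<-\lambda(R)R\}$. For $x\in G$, (5.2) shows that $q(x,t)\cdot\nu_R$ has a fixed sign for $T(x)<t\le-\lambda(R)R$. This sign divides $G$ into two disjoint open sets.

Fix $\delta\in(0,\frac12)$. Since $T_R\to H$ and $\lambda(R)\to0$, both caps $B_R\cap\{\pm\nu\cdot x\ge\delta R\}$ lie in $G$ for small $R$. Each cap is connected, so it carries a single sign.

The two signs differ. Indeed, at the wet points $(\pm R\nu/2,-|p_\pm|R/4)$, inequality (5.1) gives $\pm q\cdot\nu\le-|p_\pm|/4$. As $|q|\le\Lambda$, the two unit vectors $q/|q|$ stay a fixed distance apart. If the signs agreed, (5.2) would force this distance to tend to zero with $R$.

We call the two open sets $G^\pm$, according to the cap they contain. On $B_R\times\{t\le-\lambda(R)R\}$ we set
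$$\rho^\pm=\rho\,\mathbf 1_{G^\pm}(x),\qquad w^\pm=w\,\mathbf 1_{G^\pm}(x).$$
In this region, all points above $B_R\setminus G$ are dry. By (3.5), $w^\pm$ is $C^2$ in $x$, $C^1$ in $t$, and satisfies (3.4) with $\rho^\pm$. So $\rho^+$ and $\rho^-$ are continuous weak solutions of the PME. Let $P^\pm$ be their pressures.

*Step 2: flatness.* Since $\delta$ is arbitrary, Proposition 4.1 shows that, as $R\to0$,
$$R^{-1}P^\pm\big(Rx,R(t-\lambda(R))\big)\to\Pi_{p_\pm}(x,t)\quad\text{uniformly on }B_1\times(-|p_\pm|,0].$$
The positivity sets lie in $\{t>p_\pm\cdot x-o(1)\}$, because $T_R\to H$ and $H\ge p_\pm\cdot x-C\delta$ on $R^{-1}G^\pm$. Hence Theorem A.2 applies to both solutions. For all $R$ below a threshold independent of $j$, it gives
$$|D^jT(x)|\le C_jR^{1-j}\qquad\text{if }x\in G\cap B_{R/2}\text{ and }T(x)>-\tfrac R2\min|p_\pm| . \tag{6.1}$$

*Step 3: gain of a power.* Let $x$ be small with $|\nu\cdot x|>|x|/2$, so that $-\Lambda|x|\le T(x)\le-c|x|$. Choose
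$$R=|x|^\sigma,\qquad\sigma=(1+\gamma/2)^{-1}<1 .$$
Then $|x|=o(R)$ and $\lambda(R)R\le R^{\gamma/2}|x|=o(|x|)$. So (6.1) applies and gives
$$|D^jT(x)|\le C_j|x|^{-\sigma(j-1)}\qquad\text{for all }j\ge1. \tag{6.2}$$
Choose $\ell$ so large that (6.2) holds for $|x|<2/\ell$, that $\sigma\le1-1/\ell$, and that $1/\ell\le|p_\pm|\le\ell$. Then $C_j$ depends only on $n,m,j,\ell$.

For $x\in\mathcal C^\pm$ and $0\le s\le1/\ell$, estimate (6.2) holds at $x\pm s\nu$, and $|x\pm s\nu|\ge s$. Let $J=j\ell$. Taylor's formula based at $x\pm\nu/\ell$ gives
$$|D^jT(x)|\le C+C\int_0^{1/\ell}s^{J-j-1}\,s^{-\sigma(J-1)}\,ds .$$
Since $J-j\ge\sigma J$, the integral converges. It is bounded in terms of $j$ and $\ell$ alone, because its exponent is at least $-1/\ell$. ∎

*Proof of Theorem 2.2.* The statements on $E$ were proved in Section 5. Divide $\Sigma\setminus E$ into countably many sets $S$, each satisfying three conditions:

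- all points of $S$ have the same $\ell$ in Lemma 6.1;
- their vectors $\nu$ are within $1/10$ of one unit vector $e$;
- $\operatorname{diam}S\le1/(10\ell)$.

For $x\in S$ and a multi-index $\alpha$, let $T^\pm_\alpha(x)$ be the limit of $D^\alpha T$ at the vertex of the cone $\mathcal C^\pm$ based at $x$. This limit exists by Lemma 6.1. The terms of order zero and one are $T(x)$ and $p_\pm(x)$.

Let $x,z\in S$ and $d=|x-z|>0$. The point $y=x\pm5de$ belongs to the cones $\mathcal C^\pm$ based at both $x$ and $z$. Let $Q$ be the Taylor polynomial of $T$ at $y$, of degree $N$. Taylor's formula along the segments from $y$ to $x$ and to $z$ gives
$$|T^\pm_\alpha(x)-D^\alpha Q(x)|+|T^\pm_\alpha(z)-D^\alpha Q(z)|\le C(n,m,N,\ell)\,d^{N+1-|\alpha|}$$
for $|\alpha|\le N$. This implies Whitney's compatibility conditions at every order. Theorem A.3 provides $T^\pm\in C^\infty(\mathbb R^n)$ with $D^\alpha T^\pm=T^\pm_\alpha$ on $S$, which proves the first assertion.

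The set
$$\mathcal M=\{T^+=T^-,\ \nabla T^+\ne\nabla T^-\}$$
is a $C^\infty$ hypersurface containing $S$. At a point of $S$, both its normal $p_+-p_-$ and the vector $\nabla T^+=p_+$ are parallel to $\nu$. So every point of $S$ is a critical point of the smooth function $T^+|_{\mathcal M}$. Since $T=T^+$ on $S$, Theorem A.3 gives $\dim T(S)=0$. ∎

*Proof of Theorem 2.3.* By Theorem 2.2, $\dim T(\Sigma\setminus E)=0$. By (4.2), $T$ locally maps a subset of $E$ of diameter $d$ into an interval of length $\Lambda d^2$. Hence
$$\dim T(E)\le\tfrac12\dim E\le\tfrac{n-2}2,$$
which settles the cases $n=2$ and $n=3$.

Let $n\ge4$, $s>n-4$ and $\varepsilon>0$. Locally, cover $E$ by subsets of diameters $d_i$ with $\sum_id_i^{s+2}\le\varepsilon$. Let $I_i$ be intervals of length $\Lambda d_i^2$ containing their images under $T$. The $s$-dimensional Hausdorff content of $E\cap\{T=t\}$ is at most $\sum_id_i^s\mathbf 1_{I_i}(t)$, and the time integral of this sum is at most $\Lambda\varepsilon$. So the content vanishes for almost every $t$. We let $s\downarrow n-4$ along a sequence. ∎

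## 7 Conclusion, extensions and perspectives

An AB estimate for the potential links the position of the singular points to the direction of the flow near them. Where these points spread in $n-1$ directions, the flow is essentially one-dimensional and its speed at the collision stays bounded. This confines focusing to codimension two and leaves smooth collisions as the only singularities of higher dimension.

Several questions are not settled here.

- For $n=4$, almost every time slice of $\Sigma$ has dimension zero, but we do not prove that it is empty. A rectifiability theorem for $E$ would be a natural next step.
- We do not know whether one can take $E=\mathcal F$, or whether the bound $1/2$ in dimension three is optimal.
- Our constants depend on $m$, so the results do not pass directly to the Hele-Shaw limit.
- With a drift, as in [19], the support is monotone only along streamlines. The potential $w$ would have to be adapted to this.

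## Appendix: known results

**Theorem A.1 (Basic theory; [3, 5, 9, 16, 24]).** *Under (2.1), problem (1.1) has a unique bounded weak solution, which is continuous for $t>0$. Each compact subset of $\Omega$ stays dry for a positive time, and each point is eventually wet. The pressure satisfies*
$$\Delta P\ge-\frac1{(m-1)t}.$$
*Continuous nonnegative local weak solutions are smooth where positive and obey the comparison principle on cylinders. There is $\beta=\beta(n,m)\in(0,1)$ such that their density and pressure are $\beta$-Hölder continuous on compact subsets. The Hölder norms depend only on $n$, $m$, the sets involved and the supremum of the solution.*

**Theorem A.2 (Flatness implies smoothness; [20, Theorem 1], rescaled).** *For $p\ne0$ there is $\delta>0$ with the following property. Let $P$ be the pressure of a continuous nonnegative weak solution in $B_1\times(-|p|,0]$, and assume that*
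$$\Pi_p(x,t-\delta)\le P(x,t)\le\Pi_p(x,t+\delta).$$
*Then, in $B_{1/2}\times(-|p|/2,0)$, the pressure is $C^\infty$ up to the free boundary. The free boundary there is a graph $t=T(x)$ with $\nabla T\ne0$ and $|D^jT|\le C_j$ for all $j\ge1$. The constants depend only on $n,m,j$ and on upper and lower bounds for $|p|$.*

For a sequence of solutions, the hypothesis eventually holds if $P\to\Pi_p$ uniformly and $\{P>0\}\subset\{t>p\cdot x-o(1)\}$. This is how we verify it above.

**Theorem A.3 (Whitney [25]; Morse–Sard [17, 3.4.3]).** *Let $f_\alpha$, $\alpha\in\mathbb N^n$, be bounded functions on a bounded set $S\subset\mathbb R^n$. Assume that for all $N$, all $|\alpha|\le N$ and all $x,z\in S$,*
$$\Big|f_\alpha(z)-\sum_{|\kappa|\le N-|\alpha|}f_{\alpha+\kappa}(x)\frac{(z-x)^\kappa}{\kappa!}\Big|\le C_N|z-x|^{N+1-|\alpha|}.$$
*Then some $f\in C^\infty(\mathbb R^n)$ satisfies $D^\alpha f=f_\alpha$ on $S$ for all $\alpha$.*

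*The critical values of a real $C^\infty$ function on a $C^\infty$ submanifold of $\mathbb R^n$ form a set of Hausdorff dimension zero.*
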